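\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dN}{\mathbb{N}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\PV}{P.V.}

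\begin{document}

\title[Unique continuation for anisotropic nonlocal equations]{Unique continuation and singular sets of anisotropic nonlocal elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the symmetric stable operators, which are the constant coefficient models of nonlocal elliptic theory. The known estimates for nodal and singular sets of nonlocal equations treat the fractional Laplacian and its Poincar\'e-Einstein analogues through a local extension. We study what survives for the other stable operators. For every analytic kernel we prove a H\"older three-ball inequality for equations with bounded potential, so that a nontrivial solution vanishes at most like $\exp(-r^{-\beta})$. A rate of this form does occur: strong unique continuation fails, with real potentials of any finite smoothness, for every nonconstant polynomial angular density, and for the sum of the fractional Laplacians of two non-proportional flat metrics. Finally, for a dense set of smooth kernels, every relatively closed subset of a ball is the nodal set and the singular set of a solution without potential.
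\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to find out whether the theory of nodal and singular sets of the fractional Laplacian belongs to nonlocal elliptic equations in general. We obtain one positive and two negative answers. We begin with the setting and the earlier work.

\subsection{Background and setup}

Estimates for the size of a nodal or singular set start from a quantitative form of unique continuation. For second order equations this is supplied by Almgren's frequency. It bounds the vanishing order, produces a polynomial tangent map at each point, and leads to measure estimates; see \cite{Lin, CNV, NV}, and \cite{SZ} for recent progress.

On the nonlocal side, the same program has been carried out for the fractional Laplacian and for the fractional GJMS operators $P_{2\gamma}$ on the conformal infinity of a Poincar\'e-Einstein manifold. These operators are Dirichlet-to-Neumann maps of local equations in one more variable \cite{GZ, CS, CG}, and the frequency of the extension is almost monotone. Working with the extension, Fall-Felli \cite{FF} and R\"uland \cite{Ru} proved strong unique continuation for $(-\Delta)^{\gamma}u = Vu$. For instance, if $V$ is $C^1$, a solution with a zero of infinite order vanishes identically. Sire-Terracini-Tortone \cite{STT} described the nodal sets. Jiang-Sire-Zhang \cite{JSZ} then obtained uniform Minkowski and Hausdorff estimates for the nodal and singular sets of solutions of $P_{2\gamma}f=0$.

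There is a basic difference between the two theories. Freezing the coefficients of a second order elliptic operator always gives the Laplacian in suitable linear coordinates. Freezing the coefficients of a nonlocal operator gives a member of an infinite dimensional family. Let $n\geq 2$, let $\gamma\in(0,1)$, and let $a$ be a smooth, even and positive function on $S^{n-1}$, which we call a \emph{density}. The associated \emph{stable operator} is
\begin{align}\label{e:L}
Lu(x)\equiv \PV\int_{\dR^n}\big(u(x)-u(x+z)\big)K(z)\,dz,\qquad K(z)\equiv \frac{a(z/|z|)}{|z|^{n+2\gamma}}.
\end{align}
It is the Fourier multiplier with symbol
\begin{align}
A(\xi)=c_{\gamma}\int_{S^{n-1}}|\xi\cdot\theta|^{2\gamma}a(\theta)\,d\theta .
\end{align}
The blow-ups of the operators $P_{2\gamma}$ correspond only to $A=Q^{\gamma}$, with $Q$ a positive quadratic form. The regularity theory applies to the whole family \cite{FR}. Our question is whether this is also true for the theory of the sets
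\begin{align}
\cZ(u)\equiv\{u=0\},\qquad \cS(u)\equiv\{u=|\nabla u|=0\}.
\end{align}

The closest earlier results that avoid an extension concern \emph{antilocality}, the property that $u=Lu=0$ on an open set forces $u\equiv0$. Liess \cite{Li} established it for a class of analytic pseudodifferential operators. Garc\'ia-Ferrero and R\"uland \cite{GR} made a branch cut argument quantitative for certain nonlocal operators, with logarithmic moduli of continuity. To our knowledge, neither H\"older propagation of smallness nor strong unique continuation had been decided for the equation $Lu=Vu$ with general $L$.

\subsection{Main results}

The first result is a unique continuation theorem for all analytic densities. It needs no regularity of the potential.

\begin{theorem}[Propagation of smallness]\label{t:three-ball}
Let $a$ be a real-analytic density and let $M>0$. There exist $C,\beta>0$ and $\theta\in(0,1)$, depending on $n,\gamma,a,M$, with the following property. If $|u|\leq 1$ on $\dR^n$ and $|Lu|\leq M|u|$ in $B_3$, then
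\begin{align}\label{e:three-ball}
\|u\|_{L^1(B_2)}\leq C\|u\|_{L^1(B_1)}^{\theta}.
\end{align}
If moreover $\|u\|_{L^1(B_1)}\geq e^{-\Lambda}$ with $\Lambda\geq1$, then
\begin{align}\label{e:rate}
\|u\|_{L^1(B_r)}\geq \exp(-C\Lambda r^{-\beta}),\qquad 0<r\leq1 .
\end{align}
\end{theorem}

In particular, the nodal set of a solution that is nontrivial in a connected domain has no interior there. For the fractional Laplacian with a $C^1$ potential, the lower bound \eqref{e:rate} improves to a power of $r$. The next theorem shows that this improvement is false for the simplest anisotropic operators.

\begin{theorem}[Failure of strong unique continuation]\label{t:flat}
Let $n\geq2$, $\gamma\in(0,1)$ and $m\in\dN$. Assume one of the following:
\begin{enumerate}
\item the density $a$ is the restriction of a polynomial and is not constant on $S^{n-1}$;
\item $A=Q_1^{\gamma}+Q_2^{\gamma}$, where $Q_1,Q_2$ are positive quadratic forms that are not proportional.
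\end{enumerate}
Then there exist real-valued functions $u\in C^m(\dR^n)\cap L^{\infty}(\dR^n)$ and $V\in C^m(\overline{B_1})$, and constants $\alpha,c,C>0$, such that
\begin{align}
Lu=Vu\quad\text{and}\quad |u(x)|+|V(x)|\leq C\exp(-c|x|^{-\alpha})\qquad\text{in }B_1,
\end{align}
while $u$ does not vanish identically in any neighborhood of the origin.
\end{theorem}

Polynomial densities are dense among all densities. Within this class, only the fractional Laplacian can have the strong unique continuation property. It already fails for $a(\theta)=1+\epsilon\theta_1^2$, for every $\epsilon>0$. The solutions above have no polynomial tangent map at the origin, so the stratification of \cite{CNV,JSZ} has no analogue there.

For smooth densities much more can go wrong, even without a potential. We call a set $\cF\subset C_c^{\infty}(B_2)$ \emph{bounded} if it is bounded in every $C^N$ norm.

\begin{theorem}[Prescribed solutions]\label{t:flexible}
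Let $\cF\subset C_c^{\infty}(B_2)$ be bounded. The densities $a$ with the following property are dense in the $C^{\infty}$ topology: for every $f\in\cF$ there is $u\in C_c^{\infty}(\dR^n)$ such that
\begin{align}
u=f\quad\text{and}\quad Lu=0\qquad\text{in }B_1 .
\end{align}
\end{theorem}

\begin{corollary}[Prescribed singular sets]\label{c:singular}
For a $C^{\infty}$-dense set of densities, the following holds. For every closed set $Z\subset\dR^n$ there is $u\in C_c^{\infty}(\dR^n)$ with $Lu=0$ in $B_1$ and
\begin{align}
\cZ(u)\cap B_1=\cS(u)\cap B_1=Z\cap B_1 .
\end{align}
\end{corollary}

Thus weak unique continuation, and with it every bound on the dimension or measure of $\cZ(u)$ and $\cS(u)$, fails for some stable operators arbitrarily close to $(-\Delta)^{\gamma}$. Dipierro-Savin-Valdinoci \cite{DSV} proved that every function is locally $\gamma$-harmonic up to a small error. Theorem \ref{t:flexible} removes the error, at the price of a small change of the operator.

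\begin{remark}
If $a$ is analytic and $Lu=0$, then $u$ is analytic with uniform bounds (Lemma \ref{l:analytic}), and its nodal set can be estimated by the classical method of \cite{DF,Lin}. Some questions in between remain open. We do not decide whether $\cZ(u)$ has measure zero in Theorem \ref{t:three-ball}. We do not obtain $V\in C^\infty$ in Theorem \ref{t:flat}, and for $n\geq3$ our example depends on two variables only. The criterion in Theorem \ref{t:criterion} is sufficient, but we do not classify all densities with strong unique continuation.
\end{remark}

\subsection{Outline of the proof and organization of the paper}

The proof of Theorem \ref{t:three-ball} treats low and high frequencies separately. Suppose that $u$ and $Lu$ are small on one side of a hyperplane. The two analytic continuations of $A$ to the imaginary conormal axis differ by an elliptic factor proportional to $\sin(\pi\gamma)$. This is the mechanism of antilocality \cite{Li,GR}. We use it to show that the low frequencies of $u$ are H\"older small across the hyperplane. The high frequencies are then controlled by the ellipticity of the equation. Splitting the frequencies of an exponentially weighted solution is an idea from the work of Tataru \cite{Ta}.

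Theorem \ref{t:flat} is a nonlocal counterpart of Alinhac's theorem \cite{Al} on differential operators with two non-conjugate complex characteristics. His potentials are complex, and our construction is different. We place sources along two thin cones and make all their moments vanish, as in Stieltjes' examples for the moment problem \cite{St}. Their potential is then flat at the vertex, by the Taylor subtraction used by Sawyer \cite{Sa}. When the symbol has two different complex singularities, the potential of each cone is exponentially larger than the source in the other cone. The quotient of the source by the potential is $V$. To keep $V$ real, we put the sources between the nodal lines.

For Theorem \ref{t:flexible}, we add to the symbol a lacunary series whose terms transport every high frequency over a definite distance. Exterior data can then produce any prescribed high frequency inside the ball. The remaining obstruction is finite dimensional, and it is removed by an argument of Bardos-Lebeau-Rauch \cite{BLR}.

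Section 2 collects preliminaries. Sections 3, 4 and 5 prove the three theorems and are independent of each other.

\medskip
{\bf Notations and conventions.}
\begin{itemize}
\item We write $\mu\equiv n-2\gamma$ and $\dN_0\equiv\{0,1,2,\ldots\}$. The letter $\nu$ denotes a multi-index.
\item The Fourier transform is $\hat u(\xi)=\int e^{-ix\cdot\xi}u\,dx$.
\item Positive constants $c$ and $C$ may change from line to line.
\end{itemize}

\section{Preliminaries}

\subsection{Symbols and fundamental solutions}\label{ss:symbols}

From \eqref{e:L} we have $\|L\phi\|_{L^1}\leq C\|\phi\|_{W^{2,1}}$. Hence $Lu$ is a distribution for every bounded $u$, and all equations are understood in this sense.

The map $a\mapsto A|_{S^{n-1}}$ multiplies the spherical harmonics of even degree $l$ by
\[
c_{n,\gamma}(-1)^{l/2}\,\frac{\Gamma(l/2-\gamma)}{\Gamma((l+n)/2+\gamma)} .
\]
These numbers are nonzero, and both they and their reciprocals grow at most polynomially. So the map is an automorphism of the space of smooth even functions, and it preserves polynomials and analytic functions.

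Let $G$ be the inverse Fourier transform of $1/A$. It is real, even and homogeneous of degree $-\mu$, and $L(G*F)=F$ for every bounded $F$ with compact support. The map $1/A\mapsto G$ is again diagonal on spherical harmonics, with polynomially bounded coefficients. Therefore, if $a$ is analytic, then $K$, $A$ and $G$ extend holomorphically to a cone $\{|\Ima z|<c|\Rea z|\}$.

\subsection{Analytic estimates}

We use two standard tools. The first is the \emph{two-constants theorem}. If $f$ is holomorphic in a plane domain, $|f|\leq M$ there, and $|f|\leq\epsilon$ on a part of the boundary with harmonic measure $\omega$, then $|f|\leq\epsilon^{\omega}M^{1-\omega}$.

The second is the existence, for $d>0$ and $N\in\dN$, of cutoff functions $\chi_{d,N}\in C_c^{\infty}(B_{2d})$ with values in $[0,1]$, equal to $1$ on $B_d$, such that
\begin{align}\label{e:cutoff}
|\p^{\nu}\chi_{d,N}|\leq (CN/d)^{|\nu|},\qquad |\nu|\leq N ;
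\end{align}
see \cite[theorem 1.4.2]{Ho}.

\begin{lemma}\label{l:analytic}
Let $a$ be analytic. If $|k|\leq1$ on $\dR^n$ and $Lk=0$ in $B_{2d}$, then $k$ extends holomorphically to the complex $cd$-neighborhood of $B_d$, and $|k|\leq C$ there.
\end{lemma}

\begin{proof}
After mollifying, translating and scaling, it suffices to show that $|\p^{\nu}k(0)|\leq(CN)^N$ for $N=|\nu|\geq2$, when $k$ is smooth and $Lk=0$ in $B_3$. Let $\chi=\chi_{1,N+2}$. Near the origin,
\[
0=(\chi G)*Lk=k-L\big((1-\chi)G\big)*k .
\]
Since $N\geq2$, the function $\p^{\nu}((1-\chi)G)$ lies in $W^{2,1}$. Its norm is at most $(CN)^N$ by \eqref{e:cutoff} and the Cauchy estimates for $G$. The claim follows.
\end{proof}

\section{Unique continuation in the analytic case}

In this section $a$ is analytic. Until the proof of Theorem \ref{t:three-ball}, constants depend only on $n,\gamma,a$, and they can be chosen uniformly over all rotations of $a$. Write $x=(x',t)\in\dR^{n-1}\times\dR$ and
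\[
Q^{\pm}\equiv\{|x'|<3,\ 0<\pm t<3\}.
\]
The main step is the following.

\begin{proposition}[One-sided propagation]\label{p:one-sided}
There exist $r_0,\theta_0\in(0,1)$ such that the following holds. If $|u|\leq1$ on $\dR^n$, $|Lu|\leq|u|$ in $B_5$, and $\|u\|_{L^1(Q^-)}\leq\epsilon$, then $\|u\|_{L^1(B_{r_0})}\leq C\epsilon^{\theta_0}$.
\end{proposition}

We fix such a function $u$, write $\epsilon=e^{-(n+3)\tau}$, and may assume that $\tau$ is large. Put $v\equiv u\one_{Q^+}$. Let $p$ be the function on $\dR^{n-1}$ with $\hat p(\xi')=e^{-|\xi'|^2/4\tau}\one_{\{|\xi'|\leq\tau\}}$. Then
\begin{align}\label{e:p}
p(x')=(\tau/\pi)^{\frac{n-1}{2}}e^{-\tau x'\cdot x'}+O(e^{-\tau/5}),
\end{align}
uniformly for $x'\in\dC^{n-1}$ with $|\Ima x'|\leq 1/100$. Convolution with $p$ is taken in the variable $x'$.

\subsection{The jump across the branch cut}

We first show that, below the hyperplane, $p*Lv$ is close to a function that continues holomorphically across $t=0$.

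\begin{lemma}\label{l:almost-holomorphic}
For each real $x'$ with $|x'|\leq1$ there is a function $f_0$, holomorphic in $\{|t|<c\}$ and bounded by $C\tau^C$, such that
\[
|t|^3\,\big|(p*Lv)(x',t)-f_0(t)\big|\leq Ce^{-\tau/5},\qquad -c<t<0 .
\]
\end{lemma}

\begin{proof}
Let $k\equiv K*(u\one_{\dR^n\setminus(Q^+\cup Q^-)})$. For $|x'|\leq2$ it is bounded and holomorphic in $|t|<c$. In $Q^-$ we have
\[
Lv-k=Lu-L(u\one_{Q^-}).
\]
Consider points with $|x'|\leq2$ and $-1<t<0$. The left side is $O(|t|^{-2})$ and its gradient is $O(|t|^{-3})$, because $v$ is supported in $\{t\geq0\}$. If $|t|\geq2e^{-\tau}$, the mollification of the right side at scale $e^{-\tau}$ is at most $C\epsilon e^{(n+2)\tau}=Ce^{-\tau}$. Hence
\[
|t|^3\,|Lv-k|\leq Ce^{-\tau},
\]
and this bound is trivial when $|t|<2e^{-\tau}$. We also have $\|Lv(\cdot,t)\|_{L^1(\dR^{n-1})}\leq C|t|^{-2}$, and $|p|\leq Ce^{-\tau/5}$ outside the unit ball. So we can take $f_0\equiv p*(k\one_{\{|x'|\leq2\}})$.
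\end{proof}

Let $B(\eta)\equiv A(\eta,1)$. Fix $C_0\geq2$ such that $B$ and $1/B$ are holomorphic and bounded on the polydisc of radius $2/C_0$, and put $\lambda_0\equiv C_0\tau$. The function $\hat v(\xi',-i\lambda)$ is bounded for real $\xi'$ and $\Rea\lambda\geq0$. We define
\begin{align}\label{e:J}
J(x',\lambda)\equiv\frac{\lambda^{2\gamma}}{(2\pi)^{n-1}}\int e^{ix'\cdot\xi'}\,\hat p(\xi')\,B(i\xi'/\lambda)\,\hat v(\xi',-i\lambda)\,d\xi' .
\end{align}
It is holomorphic for $x'\in\dC^{n-1}$ and $\Rea\lambda\geq\lambda_0$, and $|J|\leq C\tau^C|\lambda|^2e^{\tau|\Ima x'|}$.

\begin{lemma}[Smallness of the jump]\label{l:jump}
For real $x'$ with $|x'|\leq1$ and for $\lambda\in[2\lambda_0,3\lambda_0]$, we have $|J(x',\lambda)|\leq Ce^{-c\tau}$.
\end{lemma}

\begin{proof}
Since $A$ is even and homogeneous, $A(\xi)=(\pm\xi_n)^{2\gamma}B(\xi'/\xi_n)$ for $\pm\xi_n>0$. Let $|\xi'|\leq\tau$ and $t<0$. In the integral $\frac1{2\pi}\int A\,\hat v\,e^{it\xi_n}d\xi_n$, we move the two half-lines $\pm\xi_n\geq\lambda_0$ to the half-line $\xi_n=-i\lambda$, $\lambda\geq\lambda_0$. The two branches of $A$ arrive there with the values $e^{\mp i\pi\gamma}\lambda^{2\gamma}B(i\xi'/\lambda)$. This gives
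\begin{align}\label{e:cut}
(p*Lv)(x',t)=f_1(t)-\frac{\sin\pi\gamma}{\pi}f(t),\qquad f(t)\equiv\int_{\lambda_0}^{\infty}J(x',\lambda)e^{\lambda t}\,d\lambda .
\end{align}
Here $f_1$ comes from the segment $[-\lambda_0,\lambda_0]$ and two quarter circles, so it is entire and $|f_1(t)|\leq C\tau^Ce^{\lambda_0|t|}$. The computation is justified for $v\in C_c^{\infty}(Q^+)$, and it extends by approximation in $L^1$.

As $\sin\pi\gamma\neq0$, Lemma \ref{l:almost-holomorphic} and \eqref{e:cut} provide a function $f_2$, holomorphic in $|t|<c$, such that
\[
|f_2(t)|\leq C\tau^Ce^{\lambda_0|t|},\qquad |t^3(f-f_2)|\leq Ce^{-\tau/5}\ \text{ on }(-c,0).
\]
Rotating the ray of integration in \eqref{e:cut} about $\lambda_0$, by angles up to $\pm\pi/2$, extends $f$ to the sector $|\arg t|\geq\pi/8$. There
\[
|f(t)|\leq C\tau^C\big(|t|^{-1}+|t|^{-3}\big)e^{\lambda_0\Rea t}.
\]
We apply the two-constants theorem to $t^3(f-f_2)$ in the two sectors $\{|t|<h,\ \pi/8<|\arg t|<\pi\}$, where it is bounded by $C\tau^Ce^{C_0h\tau}$. At points with $|t|\leq h/2$ and $|\arg t|\geq\pi/4$, the harmonic measure of the side $(-h,0)$ is bounded below independently of $h$. Fixing $h$ small, we obtain $|t^3(f-f_2)|\leq Ce^{-c\tau}$ at all such points.

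For $\lambda\in[2\lambda_0,3\lambda_0]$, Laplace inversion gives
\[
J(x',\lambda)=\frac1{2\pi i}\int f(t)e^{-\lambda t}\,dt .
\]
We take the contour to consist of the rays $\arg t=\pm\pi/4$, joined by the arc of $|t|=1/\lambda$ that meets the negative axis. The part where $|t|\geq h/2$ contributes at most $C\tau^Ce^{-(\lambda-\lambda_0)h/3}$. On the remaining part, $f-f_2$ contributes at most $C\tau^3e^{-c\tau}$. For $f_2$ we replace this part by the vertical segment with the same endpoints, and obtain at most $C\tau^Ce^{\lambda_0h/2-\lambda h/3}$. All three terms are exponentially small in $\tau$.
\end{proof}

\subsection{Low and high frequencies}

For $r\in(0,1)$ we introduce the weight
\[
w(x)\equiv e^{-\tau(|x'|^2+rt)} .
\]

\begin{lemma}[Low frequencies]\label{l:low}
There is $c_0>0$, independent of $r$, such that $|\widehat{wv}(\xi)|\leq Ce^{-c_0r\tau}$ for $|\xi|\leq2c_0\tau$.
\end{lemma}

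\begin{proof}
Let $\lambda\in[2\lambda_0,3\lambda_0]$. By Lemma \ref{l:jump} and the two-constants theorem, applied in one variable at a time, $|J|\leq Ce^{-c\tau}$ for $x'$ in a complex polydisc of some fixed radius $c_1$.

We next remove the factor $B$ from \eqref{e:J}. Write $1/B(\eta)=\sum b_{\nu}\eta^{\nu}$, where $|b_{\nu}|\leq C(C_0/2)^{|\nu|}$, and let $N\equiv\lfloor c_1\tau\rfloor$. For $\eta=i\xi'/\lambda$ with $|\xi'|\leq\tau$, the terms with $|\nu|>N$ add up to at most $C2^{-N}$. Therefore
\[
\int(p*v)(x',t)e^{-\lambda t}\,dt=\lambda^{-2\gamma}\sum_{|\nu|\leq N}b_{\nu}\lambda^{-|\nu|}\p_{x'}^{\nu}J+O\big(\tau^C2^{-N}e^{\tau|\Ima x'|}\big).
\]
On the polydisc of radius $c_1/2$, the Cauchy estimates bound the term of index $\nu$ by $C2^{-|\nu|}e^{-c\tau}$. So the left side is $O(e^{-c\tau})$ on a smaller fixed polydisc. We take $x'=-i\xi'/(2\tau)$ and use \eqref{e:p}. It follows that
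\[
\Psi(\xi',\lambda)\equiv\int e^{-\tau|y'|^2-i\xi'\cdot y'-\lambda t}\,v(y',t)\,dy'dt
\]
satisfies $|\Psi|\leq Ce^{-c\tau}$ for real $\xi'$ with $|\xi'|\leq c\tau$ and $\lambda\in[2\lambda_0,3\lambda_0]$.

Finally, $|\Psi|\leq C$ for $\Rea\lambda\geq0$. In the right half-plane slit along $[2\lambda_0,3\lambda_0]$, the harmonic measure of the slit is at least $c\Rea\lambda/\lambda_0$ when $|\lambda|\leq\lambda_0$. Hence $|\Psi|\leq Ce^{-c\Rea\lambda}$ there. Since $\widehat{wv}(\xi)=\Psi(\xi',r\tau+i\xi_n)$, the lemma follows.
\end{proof}

Fix $\varphi\in C_c^{\infty}(B_2)$ with $\varphi=1$ on $B_1$, and let $\cH\equiv1-\varphi(D/c_0\tau)$. Iterating Bernstein's inequality for functions with spectrum in $\{|\xi|\geq c_0\tau\}$, we get
\begin{align}\label{e:Bernstein}
\|\cH g\|_{L^1}\leq C(C/\tau)^N\max_{|\nu|=N}\|\p^{\nu}g\|_{L^1},\qquad N\in\dN_0 .
\end{align}
For a small constant $\kappa$ and for $d\geq d_0\equiv1/(\kappa\tau)$, write $\chi_d\equiv\chi_{d,\lceil\kappa\tau d\rceil}$.

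\begin{lemma}[High frequencies]\label{l:high}
We can fix $\kappa$, and then $r\leq c_0$, such that for all large $\tau$,
\[
\|\cH(\chi_rwu)\|_{L^1}\leq C\tau^{-2\gamma}\|wLu\|_{L^1(B_{4r})}+Ce^{-r^2\tau}.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be either $\chi_r$, in which case we put $d=r$, or a product $\chi_r\cdot(\chi_{2d}-\chi_d)(\cdot-y)$ with $d_0\leq d\leq8r$. Let $g$ be holomorphic with $|g|\leq1$ on the complex $cd$-neighborhood of $\supp\chi$. By \eqref{e:cutoff} and the Cauchy estimates, the derivatives of $\chi g$ of order $N=\lceil\kappa\tau d/8\rceil$ are at most $C(C\kappa\tau)^N$. We fix $\kappa$ so small that \eqref{e:Bernstein} gives
\begin{align}\label{e:gain}
\|\cH(\chi g)\|_{L^1}\leq Cd^ne^{-\kappa\tau d/8}.
\end{align}

Write $u=G*(\one_{B_{4r}}Lu)+k$. Then $|k|\leq C$ on $\dR^n$ and $Lk=0$ in $B_{4r}$. By Lemma \ref{l:analytic} and \eqref{e:gain},
\[
\|\cH(\chi_rwk)\|_{L^1}\leq Ce^{Cr^2\tau-\kappa r\tau/8}\leq Ce^{-r^2\tau}
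\]
if $r$ is small. For $y\in B_{4r}$, decompose
\[
G=\chi_{d_0}G+\sum_{d=2^jd_0}(\chi_{2d}-\chi_d)G
\]
and translate by $y$. Only the shells with $d\leq6r$ meet $\supp\chi_r$. On the complex $cd$-neighborhood of such a shell, $|wG(\cdot-y)|\leq Cw(y)d^{-\mu}e^{Cr\tau d}$. Hence, for $r$ small,
\[
\|\cH(\chi_rwG(\cdot-y))\|_{L^1}\leq Cw(y)\Big(d_0^{2\gamma}+\sum_dd^{2\gamma}e^{(Cr-\kappa/8)\tau d}\Big)\leq C\tau^{-2\gamma}w(y).
\]
Integrating against $|Lu(y)|$ over $B_{4r}$ finishes the proof.
\end{proof}

\subsection{Propagation of smallness}

\begin{proof}[Proof of Proposition \ref{p:one-sided}]
We have $w\leq e^{-r^2\tau}$ on $\{t\geq0\}\setminus B_r$, and $\|wu\|_{L^1(B_{4r}\cap Q^-)}\leq e^{4r^2\tau}\epsilon$. Therefore
\[
\|\chi_rwu-wv\|_{L^1}+\|(1-\chi_r)wu\|_{L^1(B_{4r})}\leq Ce^{-r^2\tau}.
\]
By Lemma \ref{l:low}, it follows that $|(1-\cH)(\chi_rwu)|\leq C\tau^ne^{-r^2\tau}$ everywhere. We integrate this over $B_{2r}$, and add Lemma \ref{l:high} with $|Lu|\leq|u|$:
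\[
\|\chi_rwu\|_{L^1}\leq C\tau^{-2\gamma}\|\chi_rwu\|_{L^1}+C\tau^ne^{-r^2\tau}.
\]
For large $\tau$ the first term on the right is absorbed. Since $w\geq e^{-5r^2\tau/16}$ on $B_{r/4}$, we conclude that $\|u\|_{L^1(B_{r/4})}\leq Ce^{-r^2\tau/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:three-ball}]
Fix $\rho\leq r_0/20$ with $M\rho^{2\gamma}\leq1$. Let $1\leq R\leq2$ and $z\equiv(R-9\rho^2)e_n$. Then $z+\rho Q^-\subset B_R$, and Proposition \ref{p:one-sided} applies to $u(z+\rho\,\cdot)$. The same is true after any rotation. A bounded number of the rotated balls $B_{\rho r_0}(z)$ cover $B_{R+\rho r_0/4}\setminus B_R$. Hence
\[
\|u\|_{L^1(B_{R+\rho r_0/4})}\leq C\|u\|_{L^1(B_R)}^{\theta_0},
\]
and finitely many such steps give \eqref{e:three-ball}.

Let $\ell(r)\equiv-\log\big(|B_r|^{-1}\|u\|_{L^1(B_r)}\big)\geq0$. Applied to $u(r\,\cdot)$ with $r\leq1$, inequality \eqref{e:three-ball} reads $\ell(r)\leq\theta^{-1}(\ell(2r)+C)$. Iteration gives \eqref{e:rate} with $\beta=\log_2(1/\theta)$.
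\end{proof}

\section{Zeros of infinite order in the anisotropic case}

Until Section \ref{ss:examples} we assume that $n=2$ and that $a$ is analytic. Thus $\mu=2-2\gamma\in(0,2)$.

\subsection{Complex singularities of the symbol}

For a basis $(x,y)$ of $\dR^2$ and real $w,\zeta$, put
\[
b_{x,y}(w)\equiv\frac1{A(wx^{\perp}-y^{\perp})},\qquad g_{x,y}(\zeta)\equiv G(\zeta x-y),
\]
where $\perp$ denotes rotation by a right angle.

\begin{definition}[Simple basis]\label{d:simple}
The basis $(x,y)$ is called \emph{simple} if there is $w_0$ with $\Ima w_0>0$ such that:
\begin{enumerate}
\item $b_{x,y}$ extends holomorphically to a neighborhood of $\{|w|\leq|w_0|\}\setminus\{w_0,\bar w_0\}$, but not to $w_0$;
\item near $w_0$ we have $b_{x,y}=v^{-N}\Psi(v,v^{\varsigma})$, where $v\equiv1-w/w_0$, $N\in\dN_0$, $\varsigma\in(0,1)$, and $\Psi$ is holomorphic near $(0,0)$.
\end{enumerate}
In this case we write $w(x,y)\equiv w_0$.
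\end{definition}

The main result of this section is the following criterion.

\begin{theorem}[Criterion for flat solutions]\label{t:criterion}
Suppose that the bases $(x_0,y_0)$ and $(y_0,x_0)$ are both simple, and that
\begin{align}\label{e:cycle}
|w(x_0,y_0)\,w(y_0,x_0)|<1 .
\end{align}
Then the conclusion of Theorem \ref{t:flat} holds for every $m$.
\end{theorem}

For $A=Q^{\gamma}$, the product in \eqref{e:cycle} always equals one.

We record some consequences of the definition. Let $\kappa$ be the least exponent outside $\dN_0$ that occurs in the expansion of $b_{x,y}$ at $w_0$. Then, for $|\arg v|\leq\pi$,
\begin{align}\label{e:local}
b_{x,y}=(\text{a polynomial in }v)+b_*v^{\kappa}(1+o(1)),\qquad b_*\neq0 .
\end{align}
If $(x,y)$ is near a simple basis $(x_0,y_0)$, then $wx-y=p(w)(\phi(w)x_0-y_0)$, where $p$ is an affine function near $1$ and $\phi$ is a real M\"obius map near the identity. Thus $b_{x,y}=p^{-2\gamma}\,b_{x_0,y_0}\circ\phi$. It follows that $(x,y)$ is simple, that \eqref{e:local} holds uniformly with the same $\kappa$ and a continuous $b_*$, and that
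\begin{align}\label{e:ell}
w(x,y)=\ell(y)/\ell(x).
\end{align}
Here $\ell$ is a nonzero complex linear form vanishing at $w(x_0,y_0)x_0-y_0$.

Moreover, for every $R$ slightly larger than $|w(x_0,y_0)|$ and all $(x,y)$ close enough to $(x_0,y_0)$, the function $b_{x,y}$ extends to the disc $\{|w|\leq R\}$, slit radially outwards from $w(x,y)$ and from its conjugate. We call such an $R$ an \emph{admissible radius}.

\subsection{Sources with vanishing moments}

Let $q\geq3$ be an integer, and put
\[
\alpha\equiv\frac1q,\qquad h\equiv\pi\cot\pi\alpha,\qquad H(\rho)\equiv\frac{\pi}{\sin\pi\alpha}(-\rho)^{\alpha},\quad\rho\in\dC\setminus[0,\infty).
\]
Then
\begin{align}\label{e:H}
h|\rho|^{\alpha}\leq\Rea H(\rho)\leq\frac{h|\rho|^{\alpha}}{\cos\pi\alpha}.
\end{align}
For $t\in[1,2]$ consider
\[
M_t(\rho)\equiv\prod_{\omega^q=1}\Gamma(t-\omega\rho^{\alpha}).
\]
This product does not depend on the choice of the root $\rho^{\alpha}$. It is meromorphic on $\dC$ and real on $\dR$. Its poles are simple and lie at $\rho_j(t)\equiv(t+j)^q$, $j\in\dN_0$, with residues
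\[
c_j(t)=\frac{(-1)^{j+1}q(t+j)^{q-1}}{j!}\prod_{\omega^q=1,\ \omega\neq1}\Gamma\big(t-\omega(t+j)\big).
\]
Stirling's formula gives $|\p_t^kc_j(t)|\leq C_k(1+j)^{C_k}e^{-hj}$. It also gives
\begin{align}\label{e:Stirling}
M_t(\rho)=(2\pi)^{q/2}(-\rho)^{t-\frac12}e^{-H(\rho)}\big(1+O(|\rho|^{-\alpha})\big)
\end{align}
as $\rho\to\infty$ in any closed sector that avoids the positive axis. Together with the reflection formula, it shows that $|M_t|\leq Cj^Ce^{-hj}$ on the circles $|\rho|^{\alpha}=t+j+\frac12$. So the residue theorem yields
\begin{align}\label{e:moments}
M_t(\rho)=\sum_j\frac{c_j(t)}{\rho-\rho_j(t)},\qquad\sum_jc_j(t)\rho_j(t)^k=0\quad\text{for all }k\in\dN_0 .
\end{align}
For a function $g$ on $[0,\infty)$ and $\lambda\geq1$ we define
\[
S_{t,\lambda}\,g\equiv\sum_jc_j(t)\,g\big(\rho_j(t)\lambda^{-q}\big).
\]

Now we build the sources. Let $\delta$ be small, and let $\mathsf y:[0,\delta]\to\dR^2\setminus\{0\}$ be a smooth arc transversal to the rays from the origin. Let $\chi(\sigma)\equiv\sigma^{m+1}(\delta-\sigma)^{m+1}$. Let $\psi\geq0$ be a nonzero smooth function supported in an interval $(t_*-\delta,t_*+\delta)\subset(1,2)$. We average point masses as follows:
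\begin{align}\label{e:source}
F\equiv\int\!\!\int_0^{\delta}\sum_jc_j(t)\,\rho_j(t)^{-\mu}\,\boldsymbol\delta_{\mathsf y(\sigma)/\rho_j(t)}\;\chi(\sigma)\psi(t)\,d\sigma\,dt .
\end{align}
The map $(\sigma,\lambda)\mapsto\mathsf y(\sigma)\lambda^{-q}$ is a coordinate system on a thin cone. Hence $F$ is a real $C^m$ function with compact support. Apart from the origin, it is supported where $\lambda\in t_*+\dN_0+(-\delta,\delta)$, and
\begin{align}\label{e:F-bound}
|\p^{\nu}F(\mathsf y(\sigma)\lambda^{-q})|\leq C\lambda^Ce^{-h\lambda},\qquad|\nu|\leq m .
\end{align}
By \eqref{e:moments} and the homogeneity of $G$, we have $\int F\,\p^{\nu}G=0$ for every $\nu$. The homogeneity also gives
\begin{align}\label{e:potential}
(G*F)(x\lambda^{-q})=\int\!\!\int_0^{\delta}S_{t,\lambda}\,g_{x,\mathsf y(\sigma)}\;\chi(\sigma)\psi(t)\,d\sigma\,dt .
\end{align}

\subsection{Estimates for the potential}

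\begin{lemma}[Upper bounds]\label{l:upper}
Let $R>0$.
\begin{enumerate}
\item If $g$ is bounded on $[0,\infty)$ and has a bounded holomorphic extension to $\{|\zeta|<R\}$, then $|S_{t,\lambda}\,g|\leq C\lambda^Ce^{-hR^{\alpha}\lambda}$.
\item If the functions $g_{x,\mathsf y(\sigma)}$, $\sigma\in[0,\delta]$, are holomorphic and uniformly bounded on $\{|\zeta|<R\}$, then $|\p^{\nu}(G*F)(x\lambda^{-q})|\leq C\lambda^Ce^{-hR^{\alpha}\lambda}$ for $|\nu|\leq m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k\equiv\lceil\alpha hR^{\alpha}\lambda\rceil$, and let $Tg$ be the Taylor polynomial of $g$ of degree $k-1$. The Cauchy estimates and the Schwarz lemma give
\[
|g(\zeta)-Tg(\zeta)|\leq\big(Ck+|g(\zeta)|\big)(\zeta/R)^k,\qquad\zeta\geq0 .
\]
Since $qk=hR^{\alpha}\lambda+O(1)$, for each fixed $N$ we have
\begin{align}\label{e:sup}
\sup_{s>0}\,s^Ne^{-hs}\Big(\frac{s}{R^{\alpha}\lambda}\Big)^{qk}\leq C\lambda^Ne^{-hR^{\alpha}\lambda}.
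\end{align}
By \eqref{e:moments}, $S_{t,\lambda}\,g=S_{t,\lambda}(g-Tg)$, and (1) follows.

For (2), integration by parts shows that $\p^{\nu}F$ is also orthogonal to all derivatives of $G$. So in $\int G(X-Y)\p^{\nu}F(Y)\,dY$ we may subtract from the kernel its Taylor polynomial in $X$. For $X=x\lambda^{-q}$ and $Y=\mathsf y(\sigma)s^{-q}$, the kernel equals $s^{q\mu}g_{x,\mathsf y(\sigma)}((s/\lambda)^q)$. The remainder is therefore at most
\[
\big(Cks^{q\mu}+|G(X-Y)|\big)\big(s/R^{\alpha}\lambda\big)^{qk}.
\]
We conclude by \eqref{e:F-bound}, \eqref{e:sup} and the local integrability of $G$.
\end{proof}

\begin{lemma}[Asymptotics]\label{l:asymptotics}
Let $(x_0,y_0)$ be simple with admissible radius $R$, and assume that $\Rea H(w(x_0,y_0))<hR^{\alpha}$. Then there are $\kappa_1\in\dR$ and a continuous, nowhere zero function $\mathsf C(x,y)$ such that, with $w=w(x,y)$,
\begin{align}\label{e:asymptotics}
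S_{t,\lambda}\,g_{x,y}=\lambda^{qt+\kappa_1}\Rea\Big[\mathsf C(x,y)\,(-w)^t\,e^{-\lambda H(w)}\big(1+o(1)\big)\Big]
\end{align}
as $\lambda\to\infty$. This is uniform for $t\in[1,2]$ and $(x,y)$ near $(x_0,y_0)$. Moreover,
\[
|\p_x^{\nu}S_{t,\lambda}\,g_{x,y}|\leq C_{\nu}\lambda^{C_{\nu}}e^{-\lambda\Rea H(w)} .
\]
\end{lemma}

\begin{proof}
Fourier inversion in polar coordinates gives
\[
G(X)=\frac{\Gamma(\mu)}{4\pi^2}\int_{S^1}(0-iX\cdot\omega)^{-\mu}\frac{d\omega}{A(\omega)} .
\]
The two halves of the circle contribute conjugate values, and the integrand is homogeneous of degree $-2$ in $\omega$. Parametrizing one half by the line $zx^{\perp}-y^{\perp}$, we obtain
\begin{align}\label{e:g}
g_{x,y}(\zeta)=\frac{\Gamma(\mu)}{2\pi^2}\,|x\wedge y|^{1-\mu}\Rea\int_{\dR+i0}b_{x,y}(z)\big(-i(z-\zeta)\big)^{-\mu}dz .
\end{align}

We deform the segment $[-R,R]$ into the upper semicircle of radius $R$ and a loop $\mathcal L$ around the slit. The semicircle and the remaining half-lines contribute a function of $\zeta$ that is holomorphic in $|\zeta|<R$. It is bounded on $\dR$, because $g_{x,y}$ and the contribution of $\mathcal L$ are bounded. By Lemma \ref{l:upper}(1), applied with a slightly smaller radius, its image under $S_{t,\lambda}$ is exponentially smaller than $e^{-\lambda\Rea H(w)}$. It remains to evaluate
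\[
\int_{\mathcal L}b_{x,y}(z)E(z)\,dz,\qquad E(z)\equiv S_{t,\lambda}\big[(z-\cdot)^{-\mu}\big].
\]

For $\Ima z>0$ and real $\zeta$, Euler's beta integral gives
\[
(z-\zeta)^{-\mu}=\frac{z^{2-\mu}}{\Gamma(\mu)\Gamma(2-\mu)}\int_0^{\infty}\frac{s^{1-\mu}\,ds}{(z(1+s)-\zeta)^2}.
\]
By \eqref{e:moments}, $S_{t,\lambda}[(z-\cdot)^{-2}]=-\lambda^{2q}M_t'(\lambda^qz)$. The expansion \eqref{e:Stirling} may be differentiated, and $H(\lambda^qz(1+s))=\lambda(1+s)^{\alpha}H(z)$ with $\Rea H(z)>0$. So Watson's lemma yields
\[
E(z)=e(z)\,(-z)^t\,\lambda^{qt+q/2+\mu-1}\,e^{-\lambda H(z)}\big(1+o(1)\big),
\]
locally uniformly in the upper half-plane. The function $e$ is holomorphic, nowhere zero and independent of $t$.

We now insert \eqref{e:local}, with $v=1-z/w$. The polynomial contributes nothing, because $E$ is holomorphic. We shrink $\mathcal L$ to the two sides of the slit $\{v<0\}$ and the circle $|v|=1/\lambda$. Since $H(z)=(1-v)^{\alpha}H(w)$, rescaling $v$ by $\lambda$ and using Hankel's formula gives
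\[
\int_{\mathcal L}b_{x,y}E\,dz=\pm\frac{2\pi i\,w\,b_*}{\Gamma(-\kappa)}\big(\alpha\lambda H(w)\big)^{-\kappa-1}E(w)\big(1+o(1)\big).
\]
The coefficient is nonzero because $\kappa\notin\dN_0$. This proves \eqref{e:asymptotics}.

Differentiating \eqref{e:g} in $x$ replaces $b_{x,y}$ by functions with at most a power singularity at the same point. The same argument then gives the bound for the derivatives.
\end{proof}

\subsection{Placing the sources between the nodal lines}

\begin{proof}[Proof of Theorem \ref{t:criterion}]
Multiplying $y_0$ by a positive number, we may assume by \eqref{e:cycle} that $w_1\equiv w(x_0,y_0)$ and $w_2\equiv w(y_0,x_0)$ both have modulus less than one. Fix admissible radii $R_1,R_2<1$ for the two bases. Let $\ell_1,\ell_2$ be the corresponding linear forms in \eqref{e:ell}, and put
\[
\Phi_1(x,y)\equiv H\big(\ell_1(y)/\ell_1(x)\big),\qquad\Phi_2(x,y)\equiv H\big(\ell_2(x)/\ell_2(y)\big).
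\]

\emph{Step 1. The choice of $q$.} We claim that for large $q$ the following hold at $(x_0,y_0)$.
\begin{enumerate}
\item[(a)] $\Rea\Phi_i<hR_i^{\alpha}$ for $i=1,2$.
\item[(b)] The map $(x,y)\mapsto(\Ima\Phi_1,\Ima\Phi_2)$ is a submersion.
\item[(c)] The level curve $\mathsf x(\sigma)$ of $\Ima\Phi_1(\cdot,y_0)$ through $x_0$, and the level curve $\mathsf y(\sigma)$ of $\Ima\Phi_2(x_0,\cdot)$ through $y_0$, are transversal to the rays from the origin. If they start at these points and are oriented outwards, then at $\sigma=0$,
\[
\p_{\sigma}\Rea\Phi_1(x_0,\mathsf y(\sigma))>0,\qquad\p_{\sigma}\Rea\Phi_2(\mathsf x(\sigma),y_0)>0 .
\]
\end{enumerate}

Item (a) follows from \eqref{e:H}, since $(\cos\pi\alpha)^{1/\alpha}\to1$. For the other items, note that $dH(w)\to dw/w$ as $\alpha\to0$. Hence
\[
d\Phi_1\to d\log\ell_1(y)-d\log\ell_1(x),\qquad d\Phi_2\to d\log\ell_2(x)-d\log\ell_2(y).
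\]
The form $d\arg\ell_i(x)$ is a nonzero constant multiple of $|\ell_i(x)|^{-2}\,x\wedge dx$. So the limits of $d\Ima\Phi_1$ and $d\Ima\Phi_2$ are proportional only if $|\ell_1(x_0)\ell_2(y_0)|=|\ell_1(y_0)\ell_2(x_0)|$. This is excluded by \eqref{e:cycle}, which proves (b).

By homogeneity, $x\cdot\nabla_x\Ima\Phi_1=-\alpha\Ima\Phi_1\neq0$, so $\mathsf x$ is transversal to the rays. As $\alpha\to0$ its direction tends to the radial one, along which $\log|\ell_2|$ increases. The same applies to $\mathsf y$, and (c) follows.

We now fix $q$. All three conditions are open. By (b), we can move $(x_0,y_0)$ slightly so that the two numbers $\vartheta_i\equiv\Ima\Phi_i(x_0,y_0)\neq0$ are rational multiples of $\pi$.

\emph{Step 2. The solution.} Let $t_1,t_2\in(1,2)$ and $\delta>0$, to be chosen in this order. Define $F_1$ by \eqref{e:source}, using the arc $\mathsf x|_{[0,\delta]}$ and $t_*=t_1$. Define $F_2$ in the same way, using $\mathsf y|_{[0,\delta]}$ and $t_*=t_2$. For small $\delta$ the two cones meet only at the origin. We put
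\[
u\equiv G*F_1+G*F_2 .
\]
Then $u$ is real, bounded and $C^m$, and $Lu=F_1+F_2$. For all unit vectors $x$, Lemma \ref{l:upper}(2) applies to both terms with one small radius $R$. Hence $|u(X)|\leq C\exp(-c|X|^{-\alpha})$.

\emph{Step 3. A lower bound on the supports.} Let $X=x\lambda^{-q}\in\supp F_1$. Thus $x\in\mathsf x([0,\delta])$, and $|\lambda-t_1-j|\leq\delta$ for some integer $j$. We insert \eqref{e:asymptotics} into \eqref{e:potential}. By (c) and Watson's lemma, the integral in $\sigma$ is governed by the endpoint $\sigma=0$. Therefore
\begin{align}\label{e:cross}
(G*F_2)(X)=\delta^{m+1}\!\int\lambda^{qt+\kappa_2}\Rea\Big[\mathsf C_1(x)\,(-w(x,y_0))^t\,e^{-\lambda\Phi_1(x,y_0)}\big(1+o(1)\big)\Big]\psi(t)\,dt .
\end{align}
Here $\kappa_2\in\dR$, the function $\psi\geq0$ is supported within $\delta$ of $t_2$, and $\mathsf C_1$ is continuous, nonzero and independent of $t_1,t_2,\delta$.

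By the choice of the arc, $\Ima\Phi_1(x,y_0)=\vartheta_1$ \emph{exactly}. So the argument of the bracket in \eqref{e:cross} equals
\begin{align}\label{e:phase}
\arg\mathsf C_1(x_0)+t_2\arg(-w(x_0,y_0))-(t_1+j)\vartheta_1,
\end{align}
up to an error that is as small as we like when $\delta$ is small and then $j$ is large. Modulo $\pi$, the numbers \eqref{e:phase} take finitely many values as $j$ varies. For $(t_1,t_2)$ outside finitely many lines, none of these values is $\pi/2$. We choose $(t_1,t_2)$ so that this holds, and so that it also holds with the two cones interchanged.

For small $\delta$ and large $j$, the integrand in \eqref{e:cross} then has a constant sign, and the real part is comparable in size to the modulus of the bracket. Together with the derivative bound in Lemma \ref{l:asymptotics}, this gives
\[
|(G*F_2)(X)|\geq c\lambda^{-C}e^{-\lambda\Rea\Phi_1(x,y_0)},\qquad|\p^{\nu}(G*F_2)(X)|\leq C\lambda^Ce^{-\lambda\Rea\Phi_1(x,y_0)} .
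\]

It remains to bound the potential of $F_1$ on its own support. For $x,x'\in\mathsf x([0,\delta])$,
\[
g_{x,x'}(\zeta)=(1-\zeta)^{-\mu}\,G\Big(x'+\frac{\zeta}{1-\zeta}(x'-x)\Big).
\]
Since $R_1<1$, this function is holomorphic and bounded in $|\zeta|<R_1$ when $\delta$ is small. By Lemma \ref{l:upper}(2) and (a), $G*F_1$ and its derivatives of order at most $m$ are exponentially smaller at $X$ than $G*F_2$. Consequently, on $\supp F_1\setminus\{0\}$ near the origin,
\begin{align}\label{e:lower}
|u|\geq ce^{-hR_1^{\alpha}\lambda},\qquad|\p^{\nu}u|\leq C\lambda^C|u|\quad\text{for }|\nu|\leq m .
\end{align}
The same argument applies on $\supp F_2$, with $R_2$ in place of $R_1$. In particular, $u$ does not vanish identically near the origin.

\emph{Step 4. The potential.} On a small ball about the origin, define $V\equiv(F_1+F_2)/u$ where $u\neq0$, and $V\equiv0$ elsewhere. By \eqref{e:lower}, $V$ is $C^m$ away from the origin and $Lu=Vu$. Since $R_1,R_2<1$, the bounds \eqref{e:F-bound} and \eqref{e:lower} give
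\[
|\p^{\nu}V(X)|\leq C\exp(-c|X|^{-\alpha}),\qquad|\nu|\leq m .
\]
So $V$ is $C^m$ on the whole ball. A dilation finishes the proof.
\end{proof}

\subsection{Polynomial densities and sums of fractional Laplacians}\label{ss:examples}

\begin{proof}[Proof of Theorem \ref{t:flat}]
Let $P\subset\dR^n$ be a two-dimensional subspace. On functions that are constant along $P^{\perp}$, the operator $L$ acts as the planar stable operator with symbol $A|_P$. So it suffices to verify the hypothesis of Theorem \ref{t:criterion} for one such restriction.

\emph{Case (1).} By Section \ref{ss:symbols}, $A$ is a nonconstant polynomial on the sphere. Choose $P$ so that it is nonconstant on the unit circle of $P$. Then $A|_P=p(\xi)|\xi|^{2\gamma-2l}$, where $p$ is a positive homogeneous polynomial of degree $2l\geq2$ that is not divisible by $|\xi|^2$.

The singularities of $b_{x,y}$ in the upper half-plane are one branch point with exponent $l-\gamma$ and at least one pole. They are the roots of the polynomials $P_i(wx^{\perp}-y^{\perp})$, where $P_i$ runs over the pairwise non-proportional positive quadratic factors of $|\xi|^2p(\xi)$. Their squared moduli are $P_i(y^{\perp})/P_i(x^{\perp})$, and these are distinct for a generic basis. For such a basis, both $(x,y)$ and $(y,x)$ are simple. The product in \eqref{e:cycle} is the ratio of the smallest modulus to the largest one, so it is less than one.

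\emph{Case (2).} Choose $P$ on which $Q_1$ and $Q_2$ are not proportional, and choose $x^{\perp},y^{\perp}\in P$ orthogonal for both forms. Then $Q_i(wx^{\perp}-y^{\perp})=q_i(w^2+r_i^2)$ with $q_i>0$ and, say, $0<r_1<r_2$.

For $|w|\leq r_1$, both expressions have nonnegative real part and the second one is nonzero. Hence $Q_1^{\gamma}+Q_2^{\gamma}$ does not vanish there. It follows that $(x,y)$ is simple, with $w(x,y)=ir_1$ and $\kappa=\gamma$. In the same way $(y,x)$ is simple, with $w(y,x)=i/r_2$. The product in \eqref{e:cycle} equals $r_1/r_2<1$.
\end{proof}

\section{Singular sets for smooth kernels}

In this section we prove Theorem \ref{t:flexible} and Corollary \ref{c:singular}. Fix a density $a_0$ with symbol $A_0$, and a bounded set $\cF\subset C_c^{\infty}(B_2)$.

\subsection{A lacunary perturbation of the symbol}

Choose real, even, smooth functions $\chi_1,\ldots,\chi_k$ and $\psi_1,\ldots,\psi_k$ on $\dR^n\setminus\{0\}$, homogeneous of degree zero, such that
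\[
\sum_{j=1}^k\chi_j^2=1,\qquad1\leq|\nabla\psi_j|\leq C_1\quad\text{on }\supp\chi_j\cap\{1/2\leq|\xi|\leq2\}.
\]
For $\psi_j$ one can take multiples of $(e\cdot\xi)^2/|\xi|^2$ with suitable vectors $e$. Extend both families periodically in $j$, and put $\Lambda\equiv2C_1$.

We call a sequence $0<\epsilon_j\leq2^{-j}$ \emph{admissible} if $\epsilon_j=O(\Lambda^{-Nj})$ for every $N$. Given such a sequence, let $L$ be the multiplier with symbol
\begin{align}\label{e:lacunary}
A(\xi)\equiv A_0(\xi)+|\xi|^{2\gamma}\sum_{j\geq1}\epsilon_j\,\chi_j(\xi)\cos\big(\Lambda^j\psi_j(\xi)\big).
\end{align}
The series is smooth and even on the sphere. By Section \ref{ss:symbols}, multiplying the sequence by a small constant makes $L$ a stable operator whose density is as close to $a_0$ in $C^{\infty}$ as we like. Note that the norm of $L:H^{N+2}\to H^N$ is bounded independently of the sequence.

\subsection{An exterior parametrix}

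Let $1=\varphi_0+\sum_{l\geq1}\varphi_l$ be a radial Littlewood-Paley partition, with $\varphi_l$ supported in $\{2^{l-1}\leq|\xi|\leq2^{l+1}\}$ for $l\geq1$. Let $I_l$ consist of the $k$ smallest integers $j$ with $\Lambda^j\geq100\cdot2^l$. Thus
\[
100\leq\Lambda^j2^{-l}\leq100\Lambda^k\quad\text{for }j\in I_l,\qquad\sum_{j\in I_l}\chi_j^2=1 .
\]
For $j\in I_l$, let $P_{l,j}$ be the multiplier with symbol $2\varphi_l|\xi|^{-2\gamma}\chi_j\cos(\Lambda^j\psi_j)$. Put $R\equiv200C_1\Lambda^k$ and $W\equiv\{4<|x|<R+4\}$. Fix $\rho\in C_c^{\infty}(W)$ with $\rho=1$ on $\{7\leq|x|\leq R+3\}$.

\begin{lemma}\label{l:parametrix}
For $g\in L^2(B_3)$, extended by zero, we have
\begin{align}\label{e:parametrix}
L(\rho P_{l,j}g)=\epsilon_j\,(\varphi_l\chi_j^2)(D)g+\cR_{l,j}g\quad\text{in }B_3 .
\end{align}
The kernel of $\cR_{l,j}$ has $C^N$ norm at most $C_N2^{-Nl}$ on $B_3\times B_3$ for every $N$. The constants $C_N$ do not depend on the admissible sequence.
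\end{lemma}

\begin{proof}
On $\supp(\varphi_l\chi_j)$, the gradient of $\Lambda^j\psi_j$ has length between $100$ and $R/2$. By nonstationary phase, the convolution kernel of $P_{l,j}$ and all its derivatives are $O(2^{-Nl}(1+|x|)^{-N})$ for $|x|\leq10$ and for $|x|\geq R$. Hence the kernel of $L(1-\rho)P_{l,j}$ satisfies the asserted bounds.

Next we expand the symbol of $LP_{l,j}$ into exponentials, using \eqref{e:lacunary}. The only non-oscillatory term is $\epsilon_j\varphi_l\chi_j^2$. The other terms have the phases
\[
\pm\Lambda^j\psi_j,\qquad\pm2\Lambda^j\psi_j,\qquad\pm\Lambda^j\psi_j\pm\Lambda^{j'}\psi_{j'}\quad(j'\neq j).
\]
Let $j_+$ be the largest index in such a phase. Since $\Lambda=2C_1$, the gradient of the phase has length at least $\frac12\Lambda^{j_+}2^{-l}\geq50$ on the support of the amplitude. We substitute $\xi=2^l\eta$ and apply nonstationary phase with the large parameter $\Lambda^{j_+}$. This shows that the corresponding kernel and its derivatives are $O(2^{-Nl})$ on $|x|\leq10$, uniformly in $j'$. As $\sum\epsilon_{j'}\leq1$, the lemma follows.
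\end{proof}

\subsection{Prescribed solutions and singular sets}

\begin{proof}[Proof of Theorem \ref{t:flexible}]
\emph{Step 1. The choice of the sequence.} Call a sequence $(\delta_l)$ rapidly decreasing if $\delta_l=O(2^{-Nl})$ for every $N$. Recall that $\Lambda^j$ is comparable to $2^l$ for $j\in I_l$. Hence, given countably many rapidly decreasing sequences, a diagonal argument produces an admissible sequence such that $\sum_l\sum_{j\in I_l}\epsilon_j^{-1}\delta_l<\infty$ for each of them.

We first apply this to the bounds in Lemma \ref{l:parametrix}, and obtain a sequence $(\epsilon_j^0)$. Whenever $\epsilon_j\geq c\,\epsilon_j^0$ with $0<c\leq1$, the operator
\[
\cR\equiv-\varphi_0(D)+\sum_{l\geq1}\sum_{j\in I_l}\epsilon_j^{-1}\cR_{l,j}
\]
has a smooth kernel on $B_3\times B_3$. Its $C^N$ norm is at most $C_N'/c$, with fixed constants $C_N'$.

Fix $\zeta\in C_c^{\infty}(B_2)$ with $\zeta=1$ on $B_1$. Fix countable dense subsets $\mathcal V\subset C_c^{\infty}(W)$ and $\mathcal G\subset C_c^{\infty}(B_3)$. By the uniform bounds on $\cR$ and $L$, we can choose numbers $D_N$, independent of the sequence, such that the linear space
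\[
\cX\equiv\Big\{g:\ \sup_ND_N^{-1}\|g\|_{H^N(\dR^n)}<\infty\Big\}
\]
contains $\mathcal G$ and all the functions
\[
\zeta\,\cR g\ \ (g\in L^2(B_3)),\qquad\zeta Lf\ \ (f\in\cF),\qquad\zeta Lv\ \ (v\in\mathcal V).
\]
For $g$ in the unit ball of $\cX$ and each $N$, the norms $\|P_{l,j}g\|_{H^N}$ are bounded by a fixed rapidly decreasing sequence. A second diagonal argument, applied to these sequences, gives $(\epsilon_j^1)$.

We now set $\epsilon_j\equiv c\max(\epsilon_j^0,\epsilon_j^1)$, with $c$ so small that the density of $L$ lies in a prescribed neighborhood of $a_0$. For $g\in\cX$ the series $Pg\equiv\sum_{l}\sum_{j\in I_l}\epsilon_j^{-1}P_{l,j}g$ converges in every $H^N$. If $g$ is also supported in $B_3$, then $\rho Pg\in C_c^{\infty}(W)$, and summing \eqref{e:parametrix} gives
\begin{align}\label{e:right-inverse}
L(\rho Pg)=g+\cR g\quad\text{in }B_3 .
\end{align}

\emph{Step 2. Removing the obstruction.} We claim that the functions $Lv$, $v\in\mathcal V$, span a dense subspace of $L^2(B_2)$. Its orthogonal complement is
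\[
\mathcal N\equiv\{\phi\in L^2(\dR^n):\ \supp\phi\subset\overline{B_2},\ L\phi=0\text{ in }W\}.
\]
Pairing $\phi\in\mathcal N$ with \eqref{e:right-inverse} for $g\in\mathcal G$, we find that $\phi=-\cR^*\phi$ in $B_3$. Hence $\mathcal N$ is finite dimensional and consists of smooth functions. Since $L$ commutes with derivatives, $\p_1$ maps $\mathcal N$ to itself. If $\mathcal N\neq0$, then $\p_1$ would have a complex eigenfunction with compact support, which is impossible. This proves the claim.

\emph{Step 3. The solution.} The operator $h\mapsto h+\cR(\zeta h)$ is a compact perturbation of the identity on $L^2(B_2)$. So its range is closed and has finite codimension. By Step 2, for $f\in\cF$ there are $h\in L^2(B_2)$ and $v$ in the linear span of $\mathcal V$ such that
\[
h+\cR(\zeta h)+Lv=-Lf\quad\text{in }B_2 .
\]
Multiplying by $\zeta$ shows that $g\equiv\zeta h$ belongs to $\cX$. Put
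\[
u\equiv f+v+\rho Pg\in C_c^{\infty}(\dR^n).
\]
Then $u=f$ in $B_1$. By \eqref{e:right-inverse}, $Lu=Lf+Lv+h+\cR g=0$ in $B_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:singular}]
Fix a nonnegative $\phi\in C_c^{\infty}(\dR^n)$ that is positive on $[0,1]^n$, and let $\zeta$ be as above. For a closed set $Z$, define
\[
f_Z(x)\equiv\zeta(x)\sum e^{-2^l}\phi(2^lx-z).
\]
The sum runs over those $l\in\dN$ and $z\in\dZ^n$ for which the support of $\phi(2^l\cdot-z)$ does not meet $Z$. The functions $f_Z$ form a bounded set. Each $f_Z$ is positive on $B_1\setminus Z$ and vanishes to infinite order on $Z$. Applying Theorem \ref{t:flexible} to this set proves the corollary.
\end{proof}

\end{document}
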